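\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,cite}
\usepackage{hyperref}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\poly}{poly}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bi}{\mathbf{i}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Tight update time bounds for nonadaptive turnstile streaming algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A turnstile streaming algorithm is {\em non-adaptive} if the cells probed by an update are determined by the updated index and the initial random coins. Larsen, Nelson and Nguyen gave the first update time lower bounds for such algorithms. For randomized algorithms they left a gap that is roughly quadratic or larger.

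We close this gap in the cell probe model. With universe size $n$, failure probability $\delta$ and $S$ words of space, the optimal non-adaptive update time for point query is
$$\Theta\left(1+\min\left\{\frac{\log(1/\delta)}{\log S},\ \sqrt{\frac{\log(n/\delta)}{\log S}},\ \frac{\log n}{\log S}\right\}\right).$$
For heavy hitters the first term of the minimum is absent. This holds for all $\delta\le 1/3$ whenever $\log(n/\delta)\log^{\gamma}n\le S\le 2^{(\log n)^{1-\gamma}}$ for a constant $\gamma>0$. The lower bounds hold for every $S$, and also for norm and entropy estimation. The middle term is attained by new algorithms which, for polynomially small $\delta$, are quadratically faster than every linear sketch.
\end{abstract}

\section{Introduction}
\label{sec:intro}

In a turnstile stream, a vector $v\in\Z^n$ starts at zero and receives updates $(i,\Delta)$, each of which adds $\Delta$ to $v_i$. The goal is to answer queries about $v$ using far fewer than $n$ words of memory. The standard tool is a linear sketch, and the standard way to reach failure probability $\delta$ is to keep $\Theta(\log(1/\delta))$ independent sketches \cite{AMS99,CCF04,CM05}. This multiplies both the space and the update time by $\log(1/\delta)$. The cost in space is unavoidable \cite{JW13}. The cost in time is much less well understood.

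Larsen, Nelson and Nguyen \cite{LNN15} began the study of this cost for {\em non-adaptive} algorithms, a class that contains all linear sketches. Write $S$ for the space in words and $t_u$ for the worst case update time, and put
$$\lambda=\log(eS/t_u).$$
They proved $t_u=\Omega(\log n/\lambda)$ for deterministic algorithms, matching constructions from \cite{NNW14}. For randomized algorithms with $\delta\ge n^{-O(1)}$, they proved $t_u=\Omega(\log(1/\delta)/\sqrt{\lambda\log n})$ for point query, norm estimation and entropy estimation. Their bound for heavy hitters is of order at most $\sqrt{\log(1/\delta)/\lambda}$. The first randomized bound is trivial for $\delta\ge 2^{-\sqrt{\log n}}$, and the second is trivial for constant $\delta$. At $\delta=1/\poly(n)$, both are about the square root of the update time of the known sketches. They asked whether the factor $\log(1/\delta)$ is necessary, and whether heavy hitters requires update time $\tilde\Omega(\log n)$.

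Alman and Yu \cite{AY20} later used buffering and fast matrix multiplication to obtain update time $O(\log^{0.582}n)$ on a word RAM, and $O(\log^{0.187}n)$ with arbitrary word operations. Their algorithms are adaptive, so the restriction in \cite{LNN15} cannot be dropped. We know of no later improvement for non-adaptive algorithms, on either side of the gap.

\begin{question}\label{que:main}
What is the optimal update time of a randomized non-adaptive algorithm, as a function of $n$, $\delta$ and $S$?
\end{question}

\paragraph{Our Results.}
We work in the cell probe model of \cite{LNN15}. The memory has $S$ cells of $w=\Theta(\log n)$ bits, and only probes are charged. The coins are tossed before the stream starts and can be consulted for free. An algorithm is non-adaptive if the coins and $i$ determine the set of cells probed by $(i,\Delta)$. Queries are unrestricted. The stream is chosen independently of the coins and has at most $m=n^{\Theta(1)}$ updates, each with $|\Delta|\le M\le\poly(n)$. Each query may fail with probability $\delta\le1/3$. Logarithms are base two and $n$ is sufficiently large.

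Fix a constant $0<\eps<1/2$.\footnote{The problems are stated with $\eps=1/2$ in \cite{LNN15}. For point query this endpoint has to be excluded, because $\frac12\sum_jv_j$ is always within $\|v\|_1/2$ of $v_i$.} We consider the four problems of \cite{LNN15}.
\begin{itemize}
\item {\bf $\ell_1$ heavy hitters:} find $i$ with $|v_i|\ge\|v\|_\infty-\eps\|v\|_1$.
\item {\bf Point query:} estimate a requested coordinate $v_i$ to within $\eps\|v\|_1$.
\item {\bf $\ell_p/\ell_q$ estimation ($1\le q\le p\le\infty$):} estimate $\|v\|_p$ to within $\eps\|v\|_q$.
\item {\bf Entropy estimation:} estimate the entropy of $(|v_i|/\|v\|_1)_i$ to within a factor of $2$.
\end{itemize}
Our answer to Question~\ref{que:main} has three parts.
\begin{itemize}
\item For all $S$ and $\delta$, a non-adaptive algorithm for any of the four problems has
\begin{equation}\label{eq:main}
t_u=\Omega\left(\min\left\{\frac{\log(1/\delta)}{\lambda},\ \sqrt{\frac{\log(n/\delta)}{\lambda}},\ \frac{\log n}{\lambda}\right\}\right).
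\end{equation}
For heavy hitters the first term can be deleted. For linear sketches the second term can be deleted (Theorem~\ref{thm:lower}).

\item For point query and heavy hitters these bounds are optimal up to a constant factor, whenever $\log(n/\delta)\log^\gamma n\le S\le 2^{(\log n)^{1-\gamma}}$ for a constant $\gamma>0$. The same holds for $\ell_2$ estimation with $\delta\ge n^{-O(1)}$ (Theorem~\ref{thm:tight}).

\item For $\delta=n^{-\Theta(1)}$ and only $O(\log n)$ words of space, update time $O(\sqrt{\log n\log\log n})$ suffices for point query, heavy hitters and $\ell_p$ estimation with $1\le p\le2$. Linear sketches of this size need time $\Omega(\log n)$ (Corollary~\ref{cor:small}).
\end{itemize}

\begin{remark}
For non-adaptive algorithms, this answers the two questions from \cite{LNN15} mentioned above. In space $O(\log(1/\delta))$, the factor $\log(1/\delta)$ in time is necessary when $\delta\ge2^{-\sqrt{\log n}}$, and is not necessary when $\delta=1/\poly(n)$. In space $\log^cn$ with constant $c>1$, the optimal update time for heavy hitters is $\Theta(\sqrt{\log n/\log\log n})$, for every $\delta$ from $1/3$ down to $1/\poly(n)$.
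\end{remark}

\begin{remark}
Our upper bounds count probes only, and we do not claim word RAM implementations. We do not determine the optimum outside the stated range of $S$. For example, a factor $\log\log n$ remains at $S=\Theta(\log n)$ and $\delta=1/\poly(n)$. Nor do we give exactly matching upper bounds for entropy or for general norms.
\end{remark}

\paragraph{Technique.}
Group the indices by the cells they probe. There are at most $2^{t_u\lambda}$ groups. The argument of \cite{LNN15} shows that information is lost when $\Theta(t_u)$ updated indices fall in one group, an event of probability $2^{-O(t_u^2\lambda)}$, and it charges this probability to $\delta$. We charge it to the length of the stream. If $t_u^2\lambda\ll\log n$, a polynomially long random prefix makes the event happen many times in every group, and the loss survives when the prefix is deleted. The algorithm is then no better than a noisy linear sketch. An entropy argument shows that such a sketch reveals only $O(t_u\lambda)$ bits about the position of a heavy coordinate.

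Long prefixes have been used to reduce turnstile algorithms to linear sketches by Li, Nguyen and Woodruff \cite{LNW14}, by Hosseini, Lovett and Yaroslavtsev \cite{HLY19}, and, for streams of polynomial length, by Jiang, Liu and Yu \cite{JLY26}. As in \cite{HLY19}, we feed independent random blocks and condition on the memory states between them. Those reductions concern space. Ours must also control each small set of cells. The use of geometrically growing weights comes from \cite{DIPW10,JST11,LNN15}.

For the upper bounds we buffer updates, as Alman and Yu do. A non-adaptive algorithm cannot empty its buffer on a schedule, because the stream decides which cells are probed. However, an update to an index already in the buffer needs no new room, and any other update brings a new random set of probes with which to do postponed work. An update that sees $t$ buffered updates and $t$ counters can perform $t^2$ additions, which explains the square root. The buffers use stashes \cite{KMW09} and, for large $S$, multilevel hashing \cite{BK90}.

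\section{Stream Saturation}
\label{sec:saturate}

In this section we prove a lower bound for one abstract task, which Section~\ref{sec:implications} reduces to each of the four problems. Write $t=t_u\ge1$, note that $\lambda>1$, and set
$$Q=\lfloor\min\{m,n\}^{1/30}\rfloor,\qquad a=\lceil(tw+1)/\log Q\rceil=O(t).$$
Thus $Q^a\ge2^{tw+1}$. Pad every probe set to exactly $t$ cells. Once the coins are fixed, two indices are in the same {\em class} if they have the same probe set. There are at most $\binom St\le2^{t\lambda}$ classes. To {\em feed} an integer vector $x$ means to add it to $v$ by $\|x\|_1$ updates of value $\pm1$, in order of index. An algorithm is a {\em linear sketch} if, for fixed coins, each cell holds the image of $v$ under a homomorphism to an abelian group of order at most $2^w$.

Fix a constant $\theta\in(0,1)$. A vector is {\em $(i,h)$-peaked} if it equals $he_i+u$, where $u\ge0$ and $\sum_j\sqrt{u_j}\le\theta\sqrt h$. This implies $\|u\|_1\le\theta^2h$. A {\em finder on $[N]$ with error $\delta'$} is a function of the coins, the memory and an integer $h\le Q^6$ with the following property. After any fixed stream of at most $Q^{29}$ updates of value $\pm1$ whose result is an $(i,h)$-peaked vector supported on $[N]$, it outputs $i$ with probability at least $1-\delta'$.

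\begin{theorem}\label{thm:finder}
There are constants $c,C>0$ such that the following hold for every non-adaptive algorithm with $t\lambda\le c\log n$. Let $N=2^{\lceil Ct\lambda\rceil}$. Then $N\le Q$, and:
\begin{enumerate}
\item[(i)] If there is a finder on $[N]$ with error $1/2$, then $t^2\lambda\ge c\log n$.
\item[(ii)] If the algorithm is a linear sketch, there is no finder on $[N]$ with error $1/2$.
\item[(iii)] If there is a finder on $[Q]$ with error $\delta'$, then $\log(1/\delta')=O(t^2\lambda)$.
\end{enumerate}
\end{theorem}

Part (iii) is a restatement of the argument of \cite{LNN15}. Parts (i) and (ii) rest on the following idea. We hide the peak under noise spread over many scales. Revealing the class of the peak costs $t\lambda$ bits. A linear sketch retains only $tw$ bits about the vectors supported on one class. These bits are shared among $\Theta(\log n/\lambda)$ scales, so a typical scale gets $O(t\lambda)$ of them. The difficulty is that the noise must be chosen without knowing the classes. We first carry out this argument for sketches with additive noise, and then show how to bring any non-adaptive algorithm into that form.

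\subsection{Noisy sketches}

Let $N\le Q$, and define
$$K=\lceil S/t\rceil,\qquad \kappa=\lceil8K/\theta\rceil^2,\qquad J=\lfloor\log Q/\log\kappa\rfloor,\qquad h_j=Q^5\kappa^j\quad(1\le j\le J).$$
We assume $\kappa\le Q$. Since $\log\kappa=O(\lambda)$, we have $J=\Omega(\log Q/\lambda)$. Also $h_j\le Q^6$.

An {\em item of scale $j$} is $h_j$ times a uniformly random standard basis vector of $\Z^N$. Let $W_s$ be a sum of independent items, with $K2^{s-j}$ of scale $j$ for each $1\le j<s$. Let $D$ be uniform on $\{0,\ldots,Q^3-1\}^N$ and let $\bi$ be uniform on $[N]$, all independently. The hard inputs are
$$Y_s=h_se_{\bi}+W_s+D\qquad(1\le s\le J).$$
Each $Y_s$ is $(\bi,h_s)$-peaked, because the square roots of the entries of $W_s+D$ sum to at most
$$\sum_{k\ge1}K2^k\sqrt{h_s\kappa^{-k}}+NQ^{3/2}\le\frac{4K+1}{\sqrt\kappa}\sqrt{h_s}\le\theta\sqrt{h_s}.$$
We also let $W^*$ be a sum of independent items with $K2^J$ of each scale. Note that $\|W^*\|_1\le Q^8$.

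A {\em noisy sketch} consists of a homomorphism $\phi$ from $\Z^N$ to an abelian group, a finitely supported random element $V$ of that group, and a partition of $[N]$ into at most $2^{t\lambda}$ classes. On input $y$ it reveals $\phi(y)+V$. For finitely supported random vectors $X,Y,Z$, independent of each other and of $V$, put
$$F(Y)=H(\phi(Y)+V)-H(V),\qquad F(X\mid Y)=F(X+Y)-F(Y)=I(X;\phi(X+Y)+V).$$
By data processing and by definition, respectively,
\begin{equation}\label{eq:submod}
0\le F(X\mid Y+Z)\le F(X\mid Y),\qquad F(X+Y\mid Z)=F(X\mid Y+Z)+F(Y\mid Z).
\end{equation}
The inequality is the familiar submodularity of the entropy of sums \cite{KV83}.

Let $\tau(z)$ be the total variation distance between $V$ and $V+\phi(z)$. It satisfies $\tau(-z)=\tau(z)$ and $\tau(z+z')\le\tau(z)+\tau(z')$. The {\em defect} of the sketch is the least $\xi\ge0$ such that every $a$-element subset $A$ of a class supports a nonzero integer vector $z_A$ with $\|z_A\|_\infty<Q$ and $\tau(z_A)\le\xi$. Set
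$$\Phi=8a\log Q+1+(2Q^7\xi+1/Q)\log^2Q.$$
The first lemma passes from $a$-element subsets to whole classes.

\begin{lemma}\label{lem:class}
Let $T$ be a random integer vector supported on one fixed class, with $\|T\|_1\le2Q^6$, that takes at most $Q^{\log Q}$ values. Then $F(T\mid D)\le\Phi$.
\end{lemma}
\begin{proof}
We reduce each value $y$ of $T$ to a sparse vector. Call a coordinate {\em large} if its magnitude is at least $Q$. While there are at least $a$ large coordinates, take a set $A$ of $a$ of them, and choose the sign of $z_A$ so that $\sum_{i\in A}\operatorname{sign}(y_i)(z_A)_i\le0$. Add $z_A$ repeatedly until some coordinate of $A$ is no longer large.

No addition changes a sign, so the $\ell_1$ norm never increases. As $z_A\ne0$, some fixed coordinate of $A$ shrinks in magnitude at every addition. So each stage has at most $2Q^6$ additions. Each stage lowers the number of large coordinates, so there are at most $N\le Q$ stages.

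Write the final vector as $y'+\rho$, where $y'$ consists of the large coordinates. There are at most $(N(4Q^6+1))^a\le Q^{8a}$ possibilities for $y'$. Also $\|\rho\|_1\le Q^2$, so $D+\rho$ and $D$ are within distance $1/Q$. For the original value $y$, therefore, $\phi(y+D)+V$ and $\phi(y'+D)+V$ are within distance $\beta=2Q^7\xi+1/Q$.

Given $T=y$, draw $O$ and $O'$ from an optimal coupling of these two distributions, and let $E$ indicate $O\ne O'$. The law of $O'$ depends only on $y'$, so
$$F(T\mid D)=I(T;O)\le I(T;O')+H(E)+I(T;O\mid O',E)\le8a\log Q+1+\beta\log^2Q.$$
\end{proof}

\begin{lemma}\label{lem:info}
Every noisy sketch satisfies
$$\frac1J\sum_{s=1}^JI(\bi;\phi(Y_s)+V)\le t\lambda+\frac1J\left(\Phi+\frac{F(W^*)}K\right).$$
\end{lemma}
\begin{proof}
Let $X_j$ be a new item of scale $j$, and let $Z_s=W_s+D$. For a class $P$, let $X^P_1,\ldots,X^P_J$ be independent items of scales $1,\ldots,J$, each conditioned to lie in $P$. Put $T^P_s=X_1^P+\cdots+X_s^P$. In the expectations below, $P$ has probability $|P|/N$. The class of an item is a function of the item and has entropy at most $t\lambda$. Hence
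\begin{equation}\label{eq:class}
\E_PF(X_j^P\mid Z_s)\le F(X_j\mid Z_s)\le t\lambda+\E_PF(X_j^P\mid Z_s).
\end{equation}
By \eqref{eq:submod},
\begin{align*}
F(X_s^P\mid Z_s)\le F(T_s^P\mid Z_s)&=F(X_s^P\mid T^P_{s-1}+Z_s)+F(T^P_{s-1}\mid Z_s)\\
&\le F(X_s^P\mid T^P_{s-1}+D)+\sum_{j<s}F(X_j^P\mid Z_s).
\end{align*}
Summed over $s$, the first terms on the last line telescope to $F(T_J^P\mid D)$. This is at most $\Phi$ by Lemma~\ref{lem:class}, since $N^J\le Q^{\log Q}$. Now $I(\bi;\phi(Y_s)+V)=F(X_s\mid Z_s)$, so the two halves of \eqref{eq:class} give
\begin{equation}\label{eq:sum}
\sum_sI(\bi;\phi(Y_s)+V)\le Jt\lambda+\Phi+\sum_s\sum_{j<s}F(X_j\mid Z_s).
\end{equation}

It remains to bound the double sum. For $1\le j,k\le J$, let $C_{j,k}$ be a sum of independent items with $K2^k$ of each scale $1,\ldots,j$. Let $c_{j,k}=F(X_j\mid C_{j,k})$. For $j<s$, the sum $W_s$ has at least $K2^{s-j}$ items of each scale up to $j$. Hence $F(X_j\mid Z_s)\le c_{j,s-j}$.

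Now build $C_{J,k}$ one item at a time, in increasing order of scale. By \eqref{eq:submod}, each item of scale $j$ raises $F$ by at least $c_{j,k}$. Thus
$$K2^k\sum_jc_{j,k}\le F(C_{J,k})\le F(W^*).$$
The double sum in \eqref{eq:sum} is therefore at most $\sum_{k\ge1}F(W^*)/(K2^k)=F(W^*)/K$.
\end{proof}

\subsection{From algorithms to noisy sketches}

Suppose we feed the algorithm a sequence of random vectors, called {\em blocks}, which are independent of each other and of the coins. Let $U$ be their sum. Let $\Pi$ consist of the coins and the memory states before and after each block. Each value $\pi$ of $\Pi$ defines a noisy sketch: $\phi$ is the identity, $V$ is distributed as $-U$ given $\Pi=\pi$, and the classes are those of the algorithm. Write $F_\pi$, $\tau_\pi$ and $\xi_\pi$ for the associated quantities.

\begin{lemma}\label{lem:saturate}
If $N^a\le Q$, the distributions of the blocks can be chosen so that feeding them takes at most $Q^{28}$ updates, and
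$$\E\xi_\Pi\le4Q^{-8},\qquad \E F_\Pi(W^*)\le Sw+1.$$
\end{lemma}
\begin{proof}
We allow the following distributions. For each $a$-element set $A\subseteq[N]$, we allow the uniform distribution on $\{0,\ldots,Q-1\}^A$. We also allow the distribution of $Q^8\mathbf 1-W^*$. All entries lie between $0$ and $Q^8$.

Suppose we append a block $X$, leading to the memory state $\sigma$. Given $\Pi$, the pair $(X,\sigma)$ is independent of $U$. So the potential $H(U\mid\Pi)$ increases by
\begin{equation}\label{eq:gain}
H(U+X\mid\Pi,\sigma)-H(U\mid\Pi)=I(X;U+X\mid\Pi,\sigma).
\end{equation}
Start with no blocks. As long as some allowed distribution makes \eqref{eq:gain} larger than $\eta=Q^{-17}$, append a block with that distribution. This rule depends on the algorithm but not on the outcome of its coins. After $R$ blocks the potential is at least $R\eta$ and at most $N\log(RQ^8+1)$. So the process stops with $R<Q^{19}$. Each block takes at most $Q^9$ updates. At this point \eqref{eq:gain} is at most $\eta$ for every allowed distribution.

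Take $X=Q^8\mathbf 1-W^*$. Then
$$\E F_\Pi(W^*)=I(W^*;W^*-U\mid\Pi)=I(X;U+X\mid\Pi)\le H(\sigma)+\eta\le Sw+1.$$

Next take $X$ uniform on $\{0,\ldots,Q-1\}^A$, and put $g_A(\pi)=I(X;U+X\mid\Pi=\pi,\sigma)$. Then $\E g_A(\Pi)\le\eta$. Fix $\pi$ such that $A$ lies within one class. Feeding $X$ changes only $t$ fixed cells, so $\sigma$ takes at most $2^{tw}\le Q^a/2$ values. Let $X'$ be a copy of $X$ that is conditionally independent given $\sigma$. The probability that $X=X'$ is the number of values of $\sigma$ divided by $Q^a$, which is at most $1/2$.

By Pinsker's and Jensen's inequalities, the law of $U+X$ given $X$ has expected distance at most $\sqrt{g_A(\pi)}$ from its law given $\sigma$. The triangle inequality gives $\E\tau_\pi(X-X')\le2\sqrt{g_A(\pi)}$. So some nonzero value $z_A$ of $X-X'$ has $\tau_\pi(z_A)\le4\sqrt{g_A(\pi)}$. It follows that $\xi_\pi\le4(\sum_Ag_A(\pi))^{1/2}$, and hence $\E\xi_\Pi\le4\sqrt{N^a\eta}\le4Q^{-8}$.
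\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finder}]
We choose $C$ below, and then choose $c$ small enough in terms of $C$. In particular $t\lambda\le c\log n$ ensures $N,\kappa\le Q$.

(i) Suppose $t^2\lambda<c\log n$. Then $N^a\le Q$. Feed the blocks of Lemma~\ref{lem:saturate}, and then feed $Y_s-U$ for an independent $Y_s$. This stream is independent of the coins, has at most $Q^{29}$ updates, and results in $Y_s$. The coins and the final memory are a function of $(\Pi,Y_s-U)$. The finder recovers $\bi$ from them with probability at least $1/2$. Since $\bi$ is independent of $\Pi$, Fano's inequality gives
$$I(\bi;Y_s-U\mid\Pi)\ge\tfrac12\log N-1\qquad\text{for every }s.$$
On the other hand, average Lemma~\ref{lem:info} over $\Pi$ and apply Lemma~\ref{lem:saturate}. We get
$$\frac1J\sum_sI(\bi;Y_s-U\mid\Pi)\le t\lambda+\frac{8a\log Q+2+(Sw+1)/K}{J}\le C_0t\lambda,$$
because the numerator is $O(t\log Q)$ and $J=\Omega(\log Q/\lambda)$. The constant $C_0$ does not depend on $C$ or $c$. Taking $C=2C_0+3$ gives a contradiction.

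(ii) For fixed coins, a linear sketch is a noisy sketch with $V=0$, and $F(W^*)\le Sw$. If $A$ is an $a$-element subset of a class, two vectors of $\{0,\ldots,Q-1\}^A$ have the same sketch. So the defect is zero. The calculation in (i) now applies to the stream that feeds only $Y_s$, and the condition $N^a\le Q$ is not needed.

(iii) Let $\kappa_0=\lceil2/\theta\rceil^2$. For small $c$ we have $\kappa_0^{2a}\le Q$ and $2^{t\lambda}\le\sqrt Q$. Draw $i_1,\ldots,i_{2a}$ independently and uniformly from $[Q]$, and feed $\sum_j\kappa_0^je_{i_j}$. The $j$th partial sum is $(i_j,\kappa_0^j)$-peaked. So we can find the top index, delete its weight, and repeat. This recovers the whole tuple from the coins and the memory, except with probability $2a\delta'$.

Now fix the coins. The largest class in $[Q]$ has at least $Q2^{-t\lambda}\ge\sqrt Q$ elements. The whole tuple lies in it with probability at least $2^{-2at\lambda}$. Conditioned on this, the tuple is uniform over at least $Q^a\ge2^{tw+1}$ values, while the memory takes at most $2^{tw}$ values. Recovery then fails with probability at least $1/2$. Thus $2a\delta'\ge2^{-2at\lambda-1}$, and the claim follows from $a=O(t)$.
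\end{proof}

\section{Non-adaptive Buffering}
\label{sec:buffer}

We now show how to maintain a dense sketch without touching most of its counters.

\begin{theorem}\label{thm:buffer}
Let $\gamma>0$ be a constant and let $2^{-\log^2n}\le\delta\le1/3$. Let $A$ be a $d\times n$ integer matrix with $d=O(\log n)$ and entries bounded by $\poly(n)$. There are non-adaptive algorithms whose memory and coins determine $Av$ throughout the stream, except with probability $\delta$, with the following bounds.
\begin{enumerate}
\item[(a)] $S=O(\log(n/\delta))$ and $t_u=O(\sqrt{\log(n/\delta)+\log n\log\log n})$.
\item[(b)] If $A$ is a $0/1$ matrix, $S=O(\log(n/\delta)\log^\gamma n)$ and $t_u=O(\sqrt{\log(n/\delta)/\log\log n})$.
\item[(c)] If $A$ is a $0/1$ matrix, $t_u=O(\sqrt{\log(n/\delta)/\log S}+\log^\gamma n)$ for any given space $S$ with $\log^{C_\gamma}n\le S\le n$. Here $C_\gamma$ is a constant.
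\end{enumerate}
\end{theorem}

Parts (b) and (c) also cover $\pm1$ matrices, which are differences of $0/1$ matrices. Put $L=\lceil\log(mn/\delta)\rceil$. Then $L=\Theta(\log(n/\delta))$ and $L=O(\log^2n)$. All three algorithms store incoming updates in the same way, with parameters $B$ and $r$. They differ in how they process the stored updates.

\subsection{Epochs}

Cut the stream into {\em epochs}. An epoch ends right after the update that brings its $B$th distinct index. An update is {\em fresh} if its index has not appeared earlier in its epoch.

A {\em token} is a pair $(i,\Delta)$ with $|\Delta|\le mM$. A {\em slot} consists of $O(1)$ cells and holds at most one token. We keep two {\em tables} of slots, two {\em stashes} of $r$ slots each, the epoch number, and the number of fresh updates in the epoch. The parity of the epoch number selects one table and one stash as {\em active}.

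Each slot of the active table is either {\em open} or {\em closed} for the whole epoch, and $O(1)$ probes at fixed addresses reveal which. Open slots are empty when the epoch begins. In the first epoch all slots are open.

Every index has its own independent {\em placement coins} and {\em work coins}. The placement coins give it a list of {\em candidate} table positions. An update $(i,\Delta)$ proceeds as follows.
\begin{enumerate}
\item If an open candidate slot of the active table, or the active stash, holds a token with index $i$, add $\Delta$ to that token and stop. The token stays even if its value becomes zero.
\item Otherwise the update is fresh. Put its token in the first empty open candidate slot. If there is none, put it in the active stash.
\item Perform a {\em work step}, which processes tokens from earlier epochs. The work coins of $i$ determine the cells it may need. Then advance the count, and start a new epoch if it reaches $B$.
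\end{enumerate}
Every update probes all cells that these steps could need, for both parities. So the algorithm is non-adaptive. It {\em fails} if the active stash overflows, or if an epoch ends while the inactive stash is nonempty.

An index may occur in many epochs, so different epochs are not independent. We avoid this problem as follows. The epochs are determined by the stream. In both constructions, the open slots will be determined by the stream and the work coins alone. Conditioned on the work coins, the distinct indices of any one epoch therefore have independent candidate lists, and they are placed in a fixed set of initially empty slots. For each epoch we will list at most $n$ bad events, defined by the stream and the coins, each of probability at most $2^{-L}$. The algorithm does not fail unless one of them occurs. There are at most $m$ epochs, so it fails with probability at most $mn2^{-L}\le\delta$.

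\subsection{Small space}

\begin{proof}[Proof of Theorem~\ref{thm:buffer}(a) and (b)]
We divide the sketch into $g^2$ {\em parts}. Each part has $d'$ {\em registers}, and a register holds an element of an abelian group in $O(1)$ cells. A token yields one {\em piece} of $O(\log n/g)$ bits for each part. The piece determines what the token adds to the registers of that part. Each table has $bB$ slots, and each index has $r$ independent uniform candidates.

For (a), take $b=4$, $g=1$ and $d'=d$. The piece is the token itself, and a register holds one coordinate of $Av$ modulo a sufficiently large integer of size $\poly(n)$.

For (b), we may assume $\gamma\le1/4$. Take $b=\lceil\log^{\gamma/5}n\rceil$ and $g=b^2$. Choose $g$ distinct primes of $\Theta(\log n/g)$ bits whose product exceeds $2mM$. Divide the rows of $A$ into $g$ groups of size at most $\lceil d/g\rceil$. A part maintains one group of rows modulo one prime $p$. The piece of $(i,\Delta)$ consists of $\Delta\bmod p$ and the entries of column $i$ in those rows. We pack $g$ counters into each register, so $d'=O(\log n/g^2)$. The parts determine $Av$ by the Chinese remainder theorem.

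\paragraph{The work step.}
Each part has an {\em inbox} and a {\em cache}, each of at most $2gr$ pieces. It also has a load count, a set $\mathcal U\subseteq[d']$ of unpaid registers, and a list of {\em debts} owed to at most $r$ registers of $\mathcal U$. Together these take $O(r)$ cells. Initially everything is empty or zero.

The work coins select a part, $r$ of its registers and $r$ table positions, all uniformly and independently. The step does the following for that part.
\begin{enumerate}
\item {\em Pay.} For each selected register in $\mathcal U$, add to it its debt and the contributions of the cached pieces. Cancel the debt and remove the register from $\mathcal U$.
\item {\em Load.} If the load count is below $g$, increment it and visit the selected slots of the inactive table and all slots of the inactive stash. Move the pieces for this part that remain in these slots to the inbox.
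\item {\em Reset.} If $|\mathcal U|\le r$, add the contributions of the cached pieces to the debts of the registers in $\mathcal U$. Then replace the cache by the inbox, empty the inbox, set the load count to zero, and set $\mathcal U=[d']$.
\end{enumerate}
Each slot records which pieces of its token remain, and it becomes empty when none do. A table slot also records the last epoch in which it was visited, and the set of parts that visited it then. It is open in epoch $e>1$ exactly when all parts visited it in epoch $e-1$. These records have $O(g^2+\log n)=O(\log n)$ bits.

The correct value of a register is always the sum of its contents, its debt, the contribution of the cache if the register is in $\mathcal U$, and the contributions of the pieces in the inbox and the slots. So $Av$ can be recovered unless the algorithm fails. The update time is $O(r)$. The times of loads and resets depend only on the stream and on the selected parts and registers.

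\paragraph{Parameters.}
For (a), let $r=\lceil C_1\sqrt{L+\log n\log\log n}\rceil$ with $C_1$ a large constant. For (b), let $r=\lceil\sqrt{4L/\log b}\rceil$. In both cases put
$$s=\lceil2d'\ln(4d')/r\rceil,\qquad W=\lceil4L/(s+g)\rceil,\qquad B=2g^2(s+g)W.$$
Then
\begin{equation}\label{eq:param}
r\ge4bg(s+g)\ln(6bg^2),\qquad r^2\log b\ge4L,\qquad B\le2^{r/2}.
\end{equation}
For the first inequality, in (a) we have $s\le1+O(r/C_1^2)$. In (b) its right side is
$$O\left(b^5\log\log n+\frac{\log n(\log\log n)^2}{br}\right)=o(r).$$
The second inequality is immediate. The third holds because $B=O(g^2L)$ is polylogarithmic and $r\ge\log^{1/3}n$. The space is $O(bB+g^2(r+d'))=O(bg^2L)$, as claimed.

\paragraph{Failure probability.}
Consider a complete epoch. A given part is selected $2(s+g)W\ge8L$ times in expectation. By a Chernoff bound it is selected at least $(s+g)W$ times, except with probability $e^{-L}$.

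Condition on the selected parts, and divide the first $(s+g)W$ steps of each part into $W$ windows of length $s+g$. Call a window {\em good} if its first $s$ steps select all but at most $r$ registers. If $d'\le r$, every window is good. Otherwise the windows are independently bad with probability at most
$$\binom{d'}r(1-r/d')^{sr}\le(d')^r(4d')^{-2r}\le16^{-r}.$$
So at least half the windows of a part are good, except with probability $2^W16^{-rW/2}\le2^{-rW}\le2^{-L}$.

A good window has a reset in one of its first $s$ steps, and each of the following $g$ steps of that part performs a load. Hence every part loads at least $gW/2$ times. In particular the inactive stash is emptied. By \eqref{eq:param}, the number of table positions that each part selects during loads is at least
$$\frac{grW}2=\frac{rB}{4g(s+g)}\ge bB\ln(6bg^2).$$
Condition also on the selected registers. The selected table positions are still independent and uniform. Take a union bound over $B$ slots and, for each of them, a part that misses it. The probability that at least $B$ slots are closed in the next epoch is at most
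$$\binom{bB}B(g^2)^B\exp\left(-B\ln(6bg^2)\right)\le(e/6)^B\le2^{-L}.$$

Finally, consider any epoch with fewer than $B$ closed slots. Given all earlier placements in the epoch, each candidate of a fresh index is closed or occupied with probability at most $2/b\le b^{-1/2}$. So its token goes to the stash with probability at most $b^{-r/2}$. By \eqref{eq:param}, the probability that $r$ tokens do so is at most $(Bb^{-r/2})^r\le b^{-r^2/4}\le2^{-L}$.
\end{proof}

\subsection{Large space}

For part (c) we need a faster way to apply a batch of tokens. Following Alman and Yu \cite{AY20}, we treat this as matrix multiplication. We use the theorem of Lotti and Romani \cite{LR83} that the rectangular exponent satisfies $\omega(1,k,1)-k\to1$ as $k\to\infty$. That is, for every $\beta>0$ there are integers $k,x\ge2$ for which the product of an $x\times x^k$ matrix and an $x^k\times x$ matrix has a bilinear algorithm over $\mathbb Q$ with at most $x^{k+1+\beta}$ multiplications.

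An {\em instruction} applies a fixed function to $O(1)$ fixed cells. A {\em program} is a sequence of {\em rounds}. A round is a set of instructions whose joint effect does not depend on their order. Write $A_i$ for column $i$ of $A$.

\begin{lemma}\label{lem:program}
Let $A$ be a $0/1$ matrix with $O(\log n)$ rows, and let $\beta>0$ be a constant. For some $z$ with $\log^2n\le z\le\log^{O(1)}n$, there is a program with $\Gamma\le z\log^\beta n$ instructions in $\Lambda\le\log^\beta n$ rounds, acting on $2z$ slots, an accumulator and scratch cells, with the following effect. It empties the slots and, for each token $(i,\Delta)$ in them, adds $\Delta A_i$ to the vector represented by the accumulator, modulo an integer larger than $2mM$. Only the last round changes the slots or the accumulator, and during that round the new value of the accumulator is held in scratch cells.
\end{lemma}
\begin{proof}
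Take $k,x$ as above for $\beta/2$. Let $\ell=\Theta(\log n)$ be a power of $x$ with $\ell\ge d$ and $2^\ell>2mM$, and pad $A$ to $\ell$ rows. Given $\ell^k$ tokens, let $X$ have the corresponding $A_i$ as columns, and let $Y$ have the binary digits of the values $\Delta\bmod2^\ell$ as rows. The required increment is $XY\cdot(1,2,\ldots,2^{\ell-1})^T$ modulo $2^\ell$.

Applied recursively, the bilinear algorithm computes $XY$ by an arithmetic circuit of size $O(\ell^{k+1+\beta/2})$ and depth $O(\log\ell)$. Evaluate it modulo a prime in $(\ell^k,2\ell^k]$. For large $n$ this prime divides none of the finitely many denominators in the algorithm, and we recover $XY$ exactly. Adding the increment to a vector of $\ell$ counters takes a further $O(\ell^2)$ additions of $\ell$-bit numbers, arranged in balanced trees. Altogether we get a Boolean circuit of size $\ell^{k+1+\beta/2}\log^{O(1)}\ell$ and depth $\log^{O(1)}\ell$.

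Let $w'$ be the largest power of two not exceeding $w$, and put $2z=w'\ell^k$. We run $w'$ copies of the circuit at once, one in each bit position, with one instruction per gate. The accumulator holds the $w'$ vectors of counters in this layout and represents their sum.

To prepare the inputs, one instruction per slot writes $A_i$ and $\Delta\bmod2^\ell$ to scratch cells, or zeros if the slot is empty. We then transpose $O(\ell^k)$ bit matrices of size $w'\times w'$. Recursive exchange of off-diagonal blocks does each transposition in $\log w'$ rounds of $w'/2$ instructions. The last round copies the outputs to the accumulator and clears the slots. In total there are $z\ell^{\beta/2}\log^{O(1)}\ell$ instructions in $\log^{O(1)}\ell$ rounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:buffer}(c)]
Apply Lemma~\ref{lem:program} with $\beta=\gamma/3$. A {\em machine} is a copy of the program's memory, together with a header and one stamp per instruction. The header stores the number of completed runs, the current round, the number of instructions executed in that round, and the last epoch in which a run was completed. A stamp stores the last run in which its instruction was executed. Of the $2z$ slots, $z$ are table slots and $z$ are {\em reserve} slots.

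Let $K_0$ be the largest power of two not exceeding $\sqrt S$, and put
$$K_j=K_0/2^j,\qquad\rho_j=16^{-2^j},\qquad B=K_0z/16,\qquad r=100+\left\lceil10\sqrt{L/\log S}\right\rceil.$$
Let $h$ be the largest $j$ with $\rho_j\ge K_0^{-1/10}$, so that $h=O(\log\log n)$. Each table consists of levels $0,\ldots,h$, and level $j$ has $K_j$ machines. For large $C_\gamma$, a machine takes at most $\sqrt S/8$ cells, so the total space is at most $S$. Moreover,
$$\rho_jK_j\ge\frac{K_0^{9/10}}{\log K_0}\ge L\quad(j\le h),\qquad 2\rho_h\le S^{-1/50},\qquad r\le z.$$
The candidate list of an index has three table slots from each of the levels $0,\ldots,h-1$, in that order, followed by $r$ table slots from level $h$. All are uniform and independent.

\paragraph{The work step.}
Let $\sigma=\lceil16(\Gamma/z)\ln(96\Lambda\Gamma)\rceil$. The step makes $\Lambda\sigma$ independent {\em attempts} on each level of the inactive table. An attempt selects a uniform machine and a uniform instruction. It executes the instruction if it belongs to the current round, it has not been executed in the current run, and the machine has not yet completed a run in this epoch. It updates the header and the stamp accordingly. This takes $O(1)$ probes.

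A machine and its slots are open in epoch $e>1$ exactly when it completed a run in epoch $e-1$. A closed machine stays unchanged until its table is inactive again. With separate coins, the step also selects a uniform machine on level $0$ of the active table. If it is open, any tokens in the inactive stash move to its first $r$ reserve slots. This moves tokens at most once per epoch, so those slots are free.

Tokens enter a machine only between runs. By the last property in Lemma~\ref{lem:program}, the total contribution of the tokens given to a machine can be read off at any time. Together with the stashes, these totals give $Av$. The update time is $O(r+(h+1)\Lambda\sigma)=O(r+\log^\gamma n)$.

\paragraph{Failure probability.}
Divide the attempts on level $j$ in a complete epoch into $\Lambda$ consecutive segments of length $B\sigma$. A machine completes a run if each of its instructions is attempted in each segment. Fix $u$ machines, and take a union bound over a segment and a missed instruction for each. The probability that none of them completes a run is at most
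$$(\Lambda\Gamma)^u\exp\left(-\frac{uB\sigma}{K_j\Gamma}\right)\le\left(96^{-2^j}\right)^u\le(\rho_j/6)^u.$$
Take $u=\rho_jK_j$, so that $\binom{K_j}u\le(e/\rho_j)^u$. Except with probability $2^{-u}\le2^{-L}$, at most a $\rho_j$ fraction of level $j$ is closed in the next epoch.

Consider an epoch in which this holds on every level. If the epoch is complete, the inactive stash is emptied except with probability $16^{-B}\le2^{-L}$.

Next let $n_j=\rho_jK_jz$, so that $n_0=B$. A token {\em reaches} level $j$ if it finds no place on earlier levels. This depends only on the placement coins for those levels. Suppose at most $n_j$ tokens reach level $j$. Then, given earlier placements, each candidate there is closed or occupied with probability at most $2\rho_j$. For $j<h$, the probability that at least $n_{j+1}$ tokens reach the next level is at most
$$\binom{n_j}{n_{j+1}}(2\rho_j)^{3n_{j+1}}\le(16e\rho_j^2)^{n_{j+1}}\le2^{-L}.$$
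For $j=h$, the probability that $r$ tokens go to the stash is at most
$$\left(B(2\rho_h)^r\right)^r\le S^{r-r^2/50}\le S^{-r^2/100}\le2^{-L}.$$
\end{proof}

\section{Implications}
\label{sec:implications}

We now apply Theorems~\ref{thm:finder} and~\ref{thm:buffer} to the four problems.

\subsection{Lower bounds for specific problems}

\begin{theorem}\label{thm:lower}
For all $S$ and all $0<\delta\le1/3$, every non-adaptive algorithm for $\ell_1$ heavy hitters, point query, $\ell_p/\ell_q$ estimation or entropy estimation satisfies \eqref{eq:main}, even if all updates are $\pm1$. The first term can be deleted for heavy hitters, and the second can be deleted for linear sketches. Both can be deleted for linear sketches that solve heavy hitters.
\end{theorem}
\begin{proof}
Choose $\theta$ small enough in terms of $\eps$. For every $N\le Q$ we give a finder on $[N]$. Its error is $\delta$ for heavy hitters and $N\delta$ for the other problems. Let $v=he_i+u$ be $(i,h)$-peaked. For the last three problems, the finder tests whether $j=i$ for each $j\in[N]$, on a separate copy of the memory. A test uses at most $h$ further updates and one query. The stream then has at most $Q^{29}+Q^6\le m$ updates.

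\paragraph{Heavy hitters.}
A correct answer $j$ has $v_j\ge h-\eps(1+\theta^2)h>\theta^2h$. Hence $j=i$.

\paragraph{Point query.}
Query $j$. A correct answer is at least $h-\eps(1+\theta^2)h>h/2$ if $j=i$. Otherwise it is at most $\theta^2h+\eps(1+\theta^2)h<h/2$.

\paragraph{$\ell_p/\ell_q$ estimation.}
Feed $-he_j$ and query. If $j=i$, a correct answer is at most $2\theta^2h$. Otherwise the vector has $\ell_p$ norm at least $h$ and $\ell_q$ norm at most $(2+\theta^2)h$. A correct answer is then at least $(1-2\eps-\theta^2)h>2\theta^2h$.

\paragraph{Entropy estimation.}
Feed $he_j$ and query. For $x\in[0,1]$ we have $x\log(1/x)\le2\min\{\sqrt x,1-x\}$. So if $j=i$, the entropy is at most $2\theta+2\theta^2$. Otherwise no coordinate has more than a $(1+\theta^2)/2$ fraction of the mass, and the entropy is at least $1/2$. A factor $2$ approximation separates the two cases.

\medskip
Now take $c$, $C$ and $N$ from Theorem~\ref{thm:finder}. If $t_u\lambda>c\log n$, the bound holds by its third term. For problems other than heavy hitters, if $(C+2)t_u\lambda>\log(1/\delta)$, it holds by its first term. In all remaining cases the finder on $[N]$ has error at most $1/2$. By part (ii) this is impossible for a linear sketch. For a general algorithm, part (i) gives $\log n=O(t_u^2\lambda)$. Part (iii) with $\delta'=Q\delta$ gives $\log(1/\delta)=O(t_u^2\lambda+\log n)$. Together these yield $t_u^2\lambda=\Omega(\log(n/\delta))$.
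\end{proof}

\subsection{Matching upper bounds}

\begin{theorem}\label{thm:tight}
Fix $0<\gamma<1$. Let $0<\delta\le1/3$ and $\log(n/\delta)\log^\gamma n\le S\le2^{(\log n)^{1-\gamma}}$. The optimal update time of a non-adaptive algorithm with space $S$ and failure probability $\delta$ is
$$\Theta\left(1+\min\left\{\frac{\log(1/\delta)}{\log S},\ \sqrt{\frac{\log(n/\delta)}{\log S}},\ \frac{\log n}{\log S}\right\}\right)$$
for point query, and also for $\ell_2/\ell_2$ estimation if $\delta\ge n^{-O(1)}$. For $\ell_1$ heavy hitters it is
$$\Theta\left(\min\left\{\sqrt{\frac{\log(n/\delta)}{\log S}},\ \frac{\log n}{\log S}\right\}\right).$$
\end{theorem}
\begin{proof}
The lower bounds follow from Theorem~\ref{thm:lower} and $\lambda\le\log(eS)$. For the upper bounds, note that estimating all coordinates to within $\eps\|v\|_1/2$ solves heavy hitters. We treat the three terms separately.

The first and third terms come from known sketches. Hash the indices $d\le\log n$ times independently into $b=\lfloor S^{\gamma/3}\rfloor$ buckets, and keep the sum of each bucket. This fits in $S$ cells and has update time $O(d)$.

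The first term matters only for $\delta\ge1/n$. By Markov's inequality, the median of the $d$ buckets of $i$ fails as a point query answer with probability at most $2^d(\eps b)^{-d/2}$ \cite{CM05}. So $d=O(1+\log(1/\delta)/\log S)$ suffices. With random signs, the sum of the squared buckets of one hash function has mean $\|v\|_2^2$ and variance at most $2\|v\|_2^4/b$ \cite{TZ12}. Taking the median gives the same bound for $\ell_2$ estimation.

For the third term, two given indices collide in more than $\eps d/2$ of the hash functions with probability at most $2^db^{-\eps d/2}$. For some $d=O(\log n/\log S)$ this is below $n^{-2}$. Fix hash functions for which no pair does so. The average of the buckets of $i$ is then always within $\eps\|v\|_1/2$ of $v_i$ \cite{NNW14}. This term is not needed for $\ell_2$ estimation, since for $\delta\ge n^{-O(1)}$ it is at least a constant times the second.

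The second term matters only if $\log(n/\delta)\le\log^2n$. By Hoeffding's inequality, there is a $\pm1$ matrix $A$ with $d=O(\log n)$ rows and $|\langle A_i,A_j\rangle|\le\eps d/2$ for all $i\ne j$. Then $\langle A_i,Av\rangle/d$ is within $\eps\|v\|_1/2$ of $v_i$ for all $i$ and $v$ \cite{NNW14}. For $\ell_2$ estimation, use a random $\pm1$ matrix with $O(\log n)$ rows \cite{AMS99}, and split the failure probability between the matrix and the buffering. It remains to maintain $Av$, for which we use Theorem~\ref{thm:buffer} with $\gamma/2$ in place of $\gamma$. If $S<\log^{C_{\gamma/2}}n$, then $\log S=O(\log\log n)$ and part (b) gives the claim. Otherwise part (c) gives it, since $\log^{\gamma/2}n\le\sqrt{\log n/\log S}$.
\end{proof}

Finally we return to the cost of the standard method of reducing the failure probability.

\begin{corollary}\label{cor:small}
For $\delta\ge2^{-\sqrt{\log n}}$, every non-adaptive algorithm for one of the four problems with $S=O(\log(1/\delta))$ has $t_u=\Omega(\log(1/\delta))$.

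For $\delta=n^{-\Theta(1)}$, the same holds for linear sketches. However, for such $\delta$, point query, $\ell_1$ heavy hitters and $\ell_p/\ell_p$ estimation with $1\le p\le2$ have non-adaptive algorithms with $S=O(\log n)$ and $t_u=O(\sqrt{\log n\log\log n})$.
\end{corollary}
\begin{proof}
For both lower bounds, Theorem~\ref{thm:lower} gives $t_u\lambda=\Omega(\log(1/\delta))=\Omega(S)$. So $x=t_u/S$ satisfies $x\log(e/x)=\Omega(1)$. This forces $\lambda=O(1)$, and hence $t_u=\Omega(\log(1/\delta))$.

For the upper bounds, apply Theorem~\ref{thm:buffer}(a). For point query and heavy hitters, use the $\pm1$ matrix from the previous proof. For $\ell_p$ estimation, use the $p$-stable sketch, which has failure probability $\delta/2$ with $O(\log(1/\delta))$ rows and entries rounded to $O(\log n)$ bits \cite{Indyk06,KNW10}.
\end{proof}

\end{document}
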